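\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\HK}{{\rm HK}}
\newcommand{\Homeo}{{\rm Homeo}}
\newcommand{\RP}{{\bf RP}}
\newcommand{\NRP}{{\bf NRP}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\hR}{\widehat R}
\newcommand{\tX}{\widetilde X}
\newcommand{\one}{{\vec 1}}
\newcommand{\zero}{{\vec 0}}

\begin{document}
\title{A relative Host--Kra--Maass structure theorem}
\author{Claude}
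\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the higher order regionally proximal relations $\RP^{[d]}(\pi)$ relative to a factor map $\pi$ between minimal systems of an abelian group. We show that they are equivalence relations whenever $\pi$ satisfies the Bronstein condition. For compactly generated acting groups we prove that $\RP^{[d]}(\pi)$ is trivial if and only if $\pi$ is an inverse limit of $d$-step nil-extensions. Up to a quotient by a compact group, these are the extensions on whose fibers a single Lie group, a product of a compact group and a nilpotent group, acts locally transitively and is normalized unipotently by the dynamics. The base is an arbitrary minimal system. Over a point we obtain short topological proofs of the theorems of Shao--Ye and Host--Kra--Maass, and for $d=1$ we recover the classical description of equicontinuous extensions.

We also prove, for an arbitrary acting group, that every distal extension of minimal systems is a fibration of dynamical cubespaces. This answers a question of Gutman and Liang.
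\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General background}

Much of the structure theory of minimal systems is relative. A system is analysed through a tower of extensions, and each extension is tested for an equicontinuous part by means of the \emph{relative regionally proximal relation}. This relation is trivial exactly when the extension is equicontinuous. It is an equivalence relation under mild hypotheses, by work of Ellis and Keynes \cite{EK71}, Veech \cite{V77} and McMahon \cite{McM78}.

A second theory, of higher order but absolute, begins with Host, Kra and Maass \cite{HKM10}. They defined relations $\RP^{[d]}(X)$ and deduced from the ergodic structure theorem \cite{HK05} that a minimal $\bZ$-system has trivial $\RP^{[d]}(X)$ exactly when it is an inverse limit of $d$-step nilsystems. Shao and Ye \cite{SY12} showed that $\RP^{[d]}(X)$ is an equivalence relation for every minimal action of an abelian group. Glasner, Gutman and Ye \cite{GGY18} found a version $\NRP^{[d]}(X)$ suited to arbitrary groups. Gutman, Manners and Varj\'u \cite{GMVI,GMVII,GMVIII} extended the structure theorem to groups with a dense compactly generated subgroup, using the nilspaces of Antol\'in Camarena and Szegedy \cite{ACS12}.

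Gutman and Liang \cite{GL20} set out to combine the two theories, and they wrote down two relations attached to a factor map $\pi$. The first, $\NRP^{[d]}(\pi)$, is the restriction of the absolute relation to the fibers of $\pi$. They proved a structure theorem for maps between minimal distal systems for which it is trivial. However, this relation does not extend the classical one. As they observe, Furstenberg's skew product is a circle extension for which $\NRP^{[d]}(\pi)$ is non-trivial for every $d$. Their second relation, $\RP^{[d]}(\pi)$, is the common generalization of the classical relative relation and of the Host--Kra--Maass relation. For $d\ge2$ and a general base we know of no earlier result on its transitivity, or on the structure of the extensions for which it is trivial.

In this paper we treat both problems. We prove that $\RP^{[d]}(\pi)$ is an equivalence relation under the hypothesis used by Veech for $d=1$, and we determine all extensions for which it is trivial. The same method answers Question 6.3 of \cite{GL20} on fibrations.

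\subsection{Cubes and filtered groups}

For a set $E$ write $E^{[k]}=E^{\{0,1\}^k}$. We identify an element of $E$ with the corresponding constant configuration, and we apply maps and products to configurations coordinatewise. A {\bf morphism of discrete cubes} is a map $\{0,1\}^n\to\{0,1\}^k$ each coordinate of which is a constant, some $\omega_i$, or some $1-\omega_i$.

Let $E$ be a group. For $a\in E$ and a face $\sigma\subseteq\{0,1\}^k$, the configuration $[a]_\sigma$ equals $a$ on $\sigma$ and the identity elsewhere. A {\bf filtration} $E_\bullet$ is a sequence of subgroups $E=E_0\supseteq E_1\supseteq\cdots$ with $[E_i,E_j]\subseteq E_{i+j}$ for all $i,j\ge0$. We do not require $E_1=E_0$. The {\bf Host--Kra cube group} $\HK^k(E_\bullet)$ is generated by the elements $[a]_\sigma$ with $a\in E_{\operatorname{codim}\sigma}$.

Let $(G,X)$ be a dynamical system, minimal or not. The group $\HK^k(G)$ is generated by the $[g]_\sigma$ with $g\in G$ and $\operatorname{codim}\sigma\le1$. The set of {\bf $k$-cubes} $C^k(X)$ is the closure of the set of $\HK^k(G)$-translates of constant configurations. It is stable under composition with morphisms of discrete cubes. If $G$ is abelian, then $C^k(X)$ is the closure of the set of {\bf orbit cubes}
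$$\bg\cdot x=(g_1^{\omega_1}\cdots g_k^{\omega_k}x)_{\omega\in\{0,1\}^k},\qquad \bg\in G^k,\ x\in X.$$

\subsection{The relative regionally proximal relations}

Let $G$ be abelian and let $\pi\colon X\to Y$ be an extension of minimal systems. The set $R_\pi=\{(x,x'):\pi(x)=\pi(x')\}$ is itself a system under the diagonal action.

\begin{definition}
The relation $\RP^{[d]}(\pi)$ consists of the pairs $(x,x')\in R_\pi$ for which some cube in $C^d(R_\pi)$ has $(x,x')$ at one vertex and pairs from the diagonal $\Delta$ at all other vertices. We say that $\pi$ {\bf has order $d$} if $\RP^{[d]}(\pi)=\Delta$.
\end{definition}

By compactness this is the relation defined with sequences in \cite[\S1.6]{GL20}. It is closed and invariant, and it decreases with $d$. We have $\RP^{[0]}(\pi)=R_\pi$, and $\RP^{[1]}(\pi)$ is the classical relative relation.

Recall that $\pi$ satisfies the {\bf Bronstein condition} if minimal points are dense in $R_\pi$. This holds for distal extensions and for RIC extensions. It also holds when $Y$ is a point, since the pairs $(x,gx)$ are minimal.

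\begin{theorem}\label{thm:equivalence}
Let $G$ be abelian, let $\pi\colon X\to Y$ be an extension of minimal systems satisfying the Bronstein condition, and let $d\ge1$.
\begin{enumerate}
\item $\RP^{[d]}(\pi)$ is a closed invariant equivalence relation.
\item If $\pi$ factors as $X\to X'\xrightarrow{\pi'}Y$, then $\RP^{[d]}(\pi')$ is the image of $\RP^{[d]}(\pi)$.
\item $X/\RP^{[d]}(\pi)$ is the largest factor of $X$ which is an extension of $Y$ of order $d$.
\end{enumerate}
\end{theorem}

The case $d=1$ is \cite[Theorem 2.6.2]{V77}, and the case where $Y$ is a point is the theorem of Shao and Ye.

\subsection{The structure theorem}

An {\bf automorphism over $Y$} is a homeomorphism $h$ of $X$ which commutes with $G$ and satisfies $\pi\circ h=\pi$. The following extensions play the role of nilsystems.

\begin{definition}\label{def:nil}
An extension $\pi\colon X\to Y$ of minimal systems is a {\bf homogeneous $d$-step nil-extension} if there are a connected Lie group $L\subseteq\Homeo(X)$, normalized by $G$, and a filtration $L=L_0\supseteq L_1\supseteq\cdots\supseteq L_d=\{1\}$ by closed connected subgroups, with the following properties.
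\begin{enumerate}
\item[(N1)] $[G,L_j]\subseteq L_{j+1}$ for $j\ge0$, and $[L,L_j]\subseteq L_{j+1}$ for $j\ge1$.
\item[(N2)] For every $x\in X$ the stabilizer $\Lambda_x\subseteq L$ is discrete, and $\Lambda_x\cap L_j$ is cocompact in $L_j$ for every $j$.
\item[(N3)] $L$ preserves each fiber of $\pi$. For each neighborhood $U$ of the identity in $L$, the set $\{(x,lx):x\in X,\ l\in U\}$ is a neighborhood of $\Delta$ in $R_\pi$.
\end{enumerate}
A {\bf $d$-step nil-extension} is the quotient of a homogeneous one by a compact group of automorphisms over $Y$.
\end{definition}

Every fiber of a homogeneous nil-extension is thus a finite union of compact homogeneous spaces of the one group $L$. Moreover $L=SN$, where $S$ is compact semisimple and commutes with both $G$ and $N$, and where $G$ and $N$ generate a $d$-step nilpotent group (Remark \ref{rem:levi}). The final quotient in the definition is needed already for $d=1$, since an isometric extension need not be a group extension.

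\begin{example}
Let $(Y,T)$ be minimal, let $\varphi\colon Y\to\bT^m$ be continuous, and let $U$ be an integer matrix with $(U-I)^d=0$. If the map $(y,v)\mapsto(Ty,Uv+\varphi(y))$ is minimal on $Y\times\bT^m$, then it is a homogeneous $d$-step nil-extension of $Y$, with $L_j=(U-I)^j\bT^m$. Here both $Y$ and $\varphi$ are arbitrary, so the extension need not be related to any nilsystem factor.
\end{example}

Our main result is the following.

\begin{theorem}\label{thm:structure}
Let $G$ be an abelian group with a dense subgroup generated by a compact set, for example $\bZ^r$ or $\bR^r$, and let $d\ge1$. An extension $\pi\colon X\to Y$ of minimal systems has order $d$ if and only if it is an inverse limit of $d$-step nil-extensions of $Y$.
\end{theorem}

The Bronstein condition is not assumed here. If $X$ is metrizable, the limit may be taken along a sequence. Together the two theorems give:

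\begin{corollary}
If $G$ is as in Theorem \ref{thm:structure} and $\pi$ satisfies the Bronstein condition, then $X/\RP^{[d]}(\pi)$ is the largest factor of $X$ which is an inverse limit of $d$-step nil-extensions of $Y$.
\end{corollary}

When $Y$ is a point our proof gives the Host--Kra--Maass theorem (Remark \ref{rem:HKM}), without using the ergodic or the nilspace structure theorem.

The outline of the proof of Theorem \ref{thm:structure} comes from \cite{HK05,ACS12,GMVII,GMVIII,GL20}. One lifts small translations through a tower of group extensions by repairing their discrepancy, and one reaches Lie structure groups by collapsing ``straight classes''. Those arguments rest on the symmetry and gluing properties of cubes. Here they are unavailable: a cube of $R_\pi$ has one fiber direction and $d$ orbit directions, and the base is arbitrary. We replace the nilspace axioms by a filtration of the Ellis group of $Y$, and we define translations by their action on cubes of the universal minimal system. The cohomological input then reduces to an iterated Gottschalk--Hedlund theorem. Cubes in the universal minimal system were used by \'Alvarez and Donoso \cite{AD25} and by \'Alvarez \cite{A26} to describe the absolute relations algebraically. The use of idempotents on faces goes back to \cite{SY12,G14,GGY18}.

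\subsection{Fibrations arising from dynamical systems}

Here $G$ is an arbitrary group. A {\bf $k$-corner} in $X$ is a map $\lambda\colon\{0,1\}^k\setminus\{\one\}\to X$ whose restriction to each face $\{\omega_i=0\}$ is a cube. The map $\pi$ is a {\bf fibration} if, for every corner $\lambda$, every cube of $Y$ extending $\pi(\lambda)$ is the image of a cube of $X$ extending $\lambda$. It is an {\bf $s$-fibration} if in addition this cube is unique when $k=s+1$.

A pair $(x,x')$ lies in $\NRP^{[s]}(X)$ if the configuration with $x'$ at $\one$ and $x$ elsewhere lies in $C^{s+1}(X)$. Put $\NRP^{[s]}(\pi)=\NRP^{[s]}(X)\cap R_\pi$. Gutman and Liang showed that maps between minimal distal systems are fibrations. The next theorem answers both parts of \cite[Question 6.3]{GL20}.

\begin{theorem}\label{thm:fibration}
Let $G$ be any group, let $\pi\colon X\to Y$ be an extension of minimal systems, and let $s\ge1$.
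\begin{enumerate}
\item If $\pi$ is distal, then it is a fibration.
\item $\pi$ is an $s$-fibration if and only if $\NRP^{[s]}(\pi)=\Delta$.
\item The map $X/\NRP^{[s]}(\pi)\to Y$ is always an $s$-fibration.
\end{enumerate}
\end{theorem}

\subsection{Conventions}
Systems are compact Hausdorff, actions are jointly continuous, and inverse limits are taken over directed sets. The group $\Homeo(X)$ carries the topology of uniform convergence. We write $L^\circ$ for the identity component of $L$. A homeomorphism, or a function with values in a Lie group, is {\bf small} if it is uniformly close to the identity. The group $G$ is abelian except in Sections \ref{sec:cubes} and \ref{sec:fibration}.

\subsection{Structure of the paper}
Section \ref{sec:cubes} contains preliminaries, and Theorem \ref{thm:equivalence} is proven in Section \ref{sec:equivalence}. The proof of Theorem \ref{thm:structure} occupies the next three sections. Section \ref{sec:lie} treats the Lie-fibered case, Section \ref{sec:approx} reduces to that case, and Section \ref{sec:converse} gives the converse. Theorem \ref{thm:fibration} is proven in Section \ref{sec:fibration}.

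\section{Cube groups in the universal minimal system}\label{sec:cubes}

Order the vertices $v\in\{0,1\}^k$ so that $|v|=\sum v_i$ is non-decreasing. Put $\sigma_v=\{\omega:\omega\ge v\}$, a face of codimension $|v|$. For a filtration $E_\bullet$, the groups $\HK^k(E_\bullet)$ are stable under composition with morphisms, and every $\varphi\in\HK^k(E_\bullet)$ has a unique expression
\begin{equation}\label{eq:normal}
\varphi=\prod_v[a_v]_{\sigma_v},\qquad a_v\in E_{|v|}.
\end{equation}
This is standard \cite[Appendix A]{GMVI}. It follows by collecting generators, using the identity
\begin{equation}\label{eq:comm}
\big[[a]_\sigma,[b]_\tau\big]=\big[[a,b]\big]_{\sigma\cap\tau}.
\end{equation}

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item Let $A\subseteq E$ be a subgroup and let $V\subseteq\{0,1\}^k$ be downward closed. If $\varphi\in\HK^k(E_\bullet)$ has values in $A$ on $V$, then $a_v\in A$ for $v\in V$. Hence $\varphi$ agrees on $V$ with an element of $\HK^k(A\cap E_\bullet)$. If $V$ contains every vertex but $\one$, then $\varphi_\one\in AE_k=E_kA$.
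\item Let $\Phi^k\subseteq E^{[k]}$, $k\ge0$, be subgroups, stable under composition with morphisms, with $\Phi^0=E$. Then $E_j=\{a:[a]_\one\in\Phi^j\}$ is a filtration and $\Phi^k=\HK^k(E_\bullet)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by induction on $v$ from $\varphi_v=\prod_{v'\le v}a_{v'}$.

In (2), composition with morphisms shows that $E_{j+1}\subseteq E_j$ and that $\HK^k(E_\bullet)\subseteq\Phi^k$. Then \eqref{eq:comm} gives $[E_i,E_j]\subseteq E_{i+j}$. Given $\varphi\in\Phi^k$, let $v$ be the first vertex where $\varphi$ is non-trivial. Restricting to the face $\{\omega\le v\}$ gives $\varphi_v\in E_{|v|}$. Multiply $\varphi$ by $[\varphi_v^{-1}]_{\sigma_v}$ and repeat.
\end{proof}

We recall some basic facts from \cite{Aus88,Vri93}. The Stone--\v Cech compactification $\beta G$ of the discrete group $G$ is a compact semigroup with continuous right multiplications. It acts on every system, and $p\mapsto px$ is continuous. Fix a minimal left ideal $M$ and an idempotent $u\in M$. Then $M$ is a minimal system, $pv=p$ for all $p\in M$ and all idempotents $v\in M$, and $\Gamma=uM$ is a group with identity $u$.

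Each minimal system $X$ is given a base point $x_0=ux_0$, and factor maps respect base points. We have $X=Mx_0$ and $uX=\Gamma x_0$. The {\bf Ellis group} of $X$ is the stabilizer of $x_0$ in $\Gamma$. Throughout, $A\subseteq F$ denote the Ellis groups of $X$ and $Y$. Points with the same image under $u$ are proximal. Hence, if $\pi$ is distal,
\begin{equation}\label{eq:distal}
\pi(x)=\pi(x')\ \text{ and }\ ux=ux'\quad\Longrightarrow\quad x=x'.
\end{equation}
In that case it follows that $\pi^{-1}(py_0)=pFx_0$ for every $p\in M$.

\begin{lemma}\label{lem:universal}
\begin{enumerate}
\item For any system $X$, every closed $\HK^k(G)$-invariant subset of $X^{[k]}$ is stable under left multiplication by $C^k(M)$.
\item $\Gamma^k:=uC^k(M)=C^k(M)\cap\Gamma^{[k]}$ equals $\HK^k(\Gamma_\bullet)$ for a filtration $\Gamma_\bullet$ of $\Gamma$.
\item If $X$ is minimal, then $C^k(X)=C^k(M)x_0$ is minimal under $\HK^k(G)$.
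\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $\HK^k(G)$ in $(\beta G)^{[k]}$ is invariant and contains the constants, so it contains $C^k(M)$. This gives (1). In particular $C^k(M)$ and $\Gamma^k$ are semigroups.

For $\gamma\in\Gamma^k$, the compact semigroup $C^k(M)\gamma$ contains an idempotent $c\gamma$. Then $uc\gamma=u$, so $\gamma$ has the inverse $uc\in\Gamma^k$. Now (2) follows from Lemma \ref{lem:algebra}(2).

The orbit closure of any $c\in C^k(M)$ contains $(uc)^{-1}c=u$, and hence all constants. This gives (3).
\end{proof}

\section{The relative relations are equivalence relations}\label{sec:equivalence}

In this section we prove Theorem \ref{thm:equivalence} and derive a weak structure theorem.

\subsection{A filtration of the Ellis group}

Let $\hR\subseteq M\times M$ be the closure of $\{(p,pf):p\in M,\ f\in F\}$. We write cubes of $\hR$ and of $R_\pi$ as pairs of configurations. Put
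$$\Phi^k=\{\varphi\in\Gamma^k:(u,\varphi)\in C^k(\hR)\}.$$

\begin{lemma}\label{lem:Phi}
There is a filtration $F_\bullet$ of $F$, depending only on $Y$, such that $\Phi^k=\HK^k(F_\bullet)$ for all $k$. If $(c,c')\in C^k(\hR)$, then
\begin{enumerate}
\item $(c,c'\varphi)\in C^k(\hR)$ for every $\varphi\in\Phi^k$;
\item $uc'=uc\varphi$ for some $\varphi\in\Phi^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $(c,cf)$ with $c\in C^k(M)$ and $f\in F$ form a dense subset of $C^k(\hR)$. This subset is stable under the flip and under the continuous maps $(c,c')\mapsto(cf_1,c'f_2)$ with $f_1,f_2\in F$. Hence so is $C^k(\hR)$.

Let $\varphi\in\Phi^k$. By Lemma \ref{lem:universal}(1) we have $(cf,cf\varphi)\in C^k(\hR)$, and therefore $(c,cf\varphi)\in C^k(\hR)$. By density and continuity of right multiplication we obtain (1). Multiplying $(c,c')$ on the left by $(uc)^{-1}$ gives (2).

By (1), $\Phi^k$ is closed under products. Multiplying $(\varphi,u)$ on the left by $\varphi^{-1}$ shows that it is closed under inverses. Clearly $\Phi^0=F$, and the groups $\Phi^k$ are stable under morphisms. Apply Lemma \ref{lem:algebra}(2).
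\end{proof}

Each $F_k$ is normal in $F$, so $F_kA$ is a group.

\begin{proposition}\label{prop:description}
Suppose that $\pi$ satisfies the Bronstein condition. A pair $(x,x')\in R_\pi$ lies in $\RP^{[k]}(\pi)$ if and only if $ux$ and $ux'$ have the same image under the natural map $uX=\Gamma/A\to\Gamma/F_kA$.
\end{proposition}

\begin{proof}
A minimal point $(x,x')\in R_\pi$ lies in $M(ux,ux')$, so it has the form $(px_0,pfx_0)$ with $f\in F$. By the Bronstein condition, evaluation at $x_0$ maps $\hR$ onto $R_\pi$. Hence it maps $C^k(\hR)$ onto $C^k(R_\pi)$.

Suppose that a cube of $R_\pi$ has $(x,x')$ at $\one$ and is diagonal elsewhere. Lift it to $(c,c')\in C^k(\hR)$, and write $uc'=uc\varphi$ with $\varphi\in\Phi^k$. Then $\varphi_\omega\in A$ for $\omega\ne\one$. Lemma \ref{lem:algebra}(1) gives $\varphi_\one\in F_kA$, as required.

Conversely, suppose that the images agree, and lift $(x,x')$ to $(p,p')\in\hR$. After multiplying $p'$ on the right by an element of $A$, we have $up'=upf$ with $f\in F_k$. Start from the constant cube $(p,p')$ and apply $u$ on each face $\{\omega_i=1\}$ in turn. Each step is a limit of elements of $\HK^k(G)$. We obtain a cube of $\hR$ with $(p,p')$ at $\zero$ and $(up,upf)$ elsewhere. Now apply Lemma \ref{lem:Phi}(1) with $\varphi=f^{-1}[f]_\zero\in\Phi^k$. The resulting cube has $(p,p')$ at $\zero$ and $(up,up)$ elsewhere. Evaluating at $x_0$ gives $(x,x')\in\RP^{[k]}(\pi)$.
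\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
Part (1) is immediate from Proposition \ref{prop:description}.

In (2), $R_\pi$ maps onto $R_{\pi'}$, so $\pi'$ satisfies the Bronstein condition. Clearly $\RP^{[d]}(\pi)$ maps into $\RP^{[d]}(\pi')$. As in the last proof, every pair in $\RP^{[d]}(\pi')$ lifts to some $(p,p')\in\hR$ with $up'\in upF_d$. Then $(px_0,p'x_0)\in\RP^{[d]}(\pi)$.

Part (3) follows from (2).
\end{proof}

\subsection{A weak structure theorem}

A proximal pair in $R_\pi$ belongs to $\RP^{[d]}(\pi)$. Indeed, choose $p\in\beta G$ with $px=px'$ and apply it on each face $\{\omega_i=1\}$. So an extension of order $d$ is distal, and thus satisfies the Bronstein condition. By Proposition \ref{prop:description} and \eqref{eq:distal},
\begin{equation}\label{eq:order}
\pi\text{ has order }d\iff\pi\text{ is distal and }F_d\subseteq A.
\end{equation}
Compactness gives the following stable form of the definition.

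\begin{lemma}\label{lem:stable}
Let $\pi$ have order $d$. For every neighborhood $U$ of $\Delta$ there is a neighborhood $V$ of $\Delta$ such that, if a cube in $C^d(R_\pi)$ has all vertices but one in $V$, then the remaining vertex is in $U$. \qed
\end{lemma}

For $\pi$ of order $d$ put $X_j=X/\RP^{[j]}(\pi)$. We obtain a tower
$$X=X_d\to X_{d-1}\to\cdots\to X_0=Y,$$
in which $X_j$ has Ellis group $F_jA$.

\begin{lemma}\label{lem:group}
If $F_{j+1}A$ is normal in $F_jA$, then $X_{j+1}\to X_j$ is the quotient by a free continuous action of a compact group $K_j=F_jA/F_{j+1}A$ of automorphisms. The action is induced by right multiplication on $M$. For $j\ge1$ the group $K_j$ is abelian.
\end{lemma}

\begin{proof}
We may assume that $X=X_{j+1}$. By normality and \eqref{eq:distal}, the formula $(px_0)b=pbx_0$ defines a free right action of $K_j$ by automorphisms, whose orbits are the fibers over $X_j$. Topologize $K_j$ by identifying it with the fiber $x_0K_j$.

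To prove joint continuity, suppose that $x_i\to x$, $b_i\to b$ and $x_ib_i\to x'$. There is a $j$-cube of $R_\pi$ with $(x_0b,x_0b_i)$ at one vertex and diagonal pairs elsewhere. Concatenating it with any of its $G$-translates gives a $(j+1)$-cube. The pair $(x_ib,x_ib_i)$ lies in the orbit closure of $(x_0b,x_0b_i)$. Hence some $(j+1)$-cube has these two pairs at two vertices and is diagonal elsewhere. In the limit we get $(xb,x')\in\RP^{[j+1]}(\pi)=\Delta$.

Thus the action is continuous. So is the multiplication of $K_j$, and by compactness so is its inversion. Finally $[F_j,F_j]\subseteq F_{j+1}$ when $j\ge1$.
\end{proof}

\begin{definition}
An extension of order $d$ is {\bf principal} if $F_{j+1}A$ is normal in $F_jA$ for all $j<d$. We call $K_0,\dots,K_{d-1}$ its {\bf structure groups}. It is {\bf Lie-fibered} if it is principal and all its structure groups are Lie groups.
\end{definition}

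\begin{proposition}\label{prop:principal}
If $X\to Y$ has order $d$, then $X=\tX/H$, where $\tX\to Y$ is principal of order $d$ and $H$ is a compact group of automorphisms of $\tX$ over $Y$.
\end{proposition}

\begin{proof}
Let $X'$ be the orbit closure of $(fx_0)_{f\in F}\in X^F$. It is a minimal distal extension of $Y$. Its Ellis group $A'=\bigcap_ffAf^{-1}$ is normal in $F$ and contains $F_d$. By Lemma \ref{lem:group}, $X_1'\to Y$ is an extension by a compact group $K$, and $X_1'$ has Ellis group $F_1A'$.

Let $\tX$ be the orbit closure of the base point in $X\times_YX_1'$. It is a minimal subset of a $K$-extension of $X$, so it is an extension of $X$ by a closed subgroup $H\subseteq K$. It is distal over $Y$, with Ellis group $\widetilde A=A\cap F_1A'\supseteq A'$, so it has order $d$ by \eqref{eq:order}.

The group $F_1\widetilde A=F_1A'$ is normal in $F$. For $j\ge1$ we have
$$[F_j,\widetilde A]\subseteq[F_j,F_1A']\subseteq F_{j+1}A'\subseteq F_{j+1}\widetilde A.$$
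Hence $\tX$ is principal.
\end{proof}

\section{Lifting translations}\label{sec:lie}

In this section we prove the Lie-fibered case of Theorem \ref{thm:structure}. It holds for every abelian group $G$.

\begin{theorem}\label{thm:lie}
A Lie-fibered extension of order $d$ is a homogeneous $d$-step nil-extension.
\end{theorem}

\subsection{Two preliminary lemmas}

For a configuration $t\in Z^{[k]}$ in an abelian group put $\partial t=\sum_\omega(-1)^{k-|\omega|}t_\omega$. For a function $f$ on a system put $\partial^kf(\bg;x)=\partial(f(\bg\cdot x))$. A {\bf $k$-cocycle} is a function $D(\bg;x)$, continuous in $x$, which satisfies in each of the $k$ group variables
$$D(\dots,gg',\dots;x)=D(\dots,g,\dots;x)+D(\dots,g',\dots;gx).$$
We give $\bR^m$ the maximum norm.

\begin{lemma}\label{lem:GH}
Let $W$ be minimal and $k\ge1$.
\begin{enumerate}
\item If $D\colon G^k\times W\to\bR^m$ is a $k$-cocycle with $\|D\|_\infty\le\varepsilon$, then $D=\partial^kf$ for a continuous $f$ with $\|f\|_\infty\le\varepsilon$.
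\item If $f\colon W\to\bR^m$ is continuous and $\partial^kf=0$, then $f$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $m=1$. Fix an invariant probability measure on $W$.

(1) For $k=1$, the Gottschalk--Hedlund theorem \cite{GH55} gives $D=\partial^1f$; any compact minimal subset of the skew product $W\times\bR$ is the graph of such an $f$. By minimality $f$ is unique up to a constant, and its oscillation is at most $\varepsilon$. The solution of mean zero therefore has norm at most $\varepsilon$.

For $k>1$, fix $g_2,\dots,g_k$ and let $f(g_2,\dots,g_k;\cdot)$ be the solution of mean zero for the first variable. Since $G$ is abelian, uniqueness shows that this is a $(k-1)$-cocycle. It is bounded by $\varepsilon$, so induction applies.

(2) By induction each function $f\circ g-f$ is constant. It has mean zero, so $f$ is invariant and hence constant.
\end{proof}

Let $Z$ be a compact abelian Lie group, written additively, with Lie algebra $\bR^m$. A small $Z$-valued function has a unique small lift to $\bR^m$. A linear identity between boundedly many small values also holds for their lifts. We use this without further comment.

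\begin{lemma}\label{lem:theta}
Let $Z$ act freely on $X$, and write $x\mapsto\bar x$ for the map to $W=X/Z$. There is a continuous $Z$-valued function $\theta(x,x')$, defined when $(\bar x,\bar x')$ lies in a closed neighborhood of the diagonal, such that
$$\theta(x,x)=0,\qquad\theta(x+s,x'+t)=\theta(x,x')+t-s\quad(s,t\in Z).$$
If $W=\varprojlim W_n$ with surjective maps, we may choose $\theta$ so that, for all large $n$, we have $\theta(x,x'')=\theta(x,x')+\theta(x',x'')$ whenever $x,x',x''$ have the same image in $W_n$.
\end{lemma}

\begin{proof}
By Gleason's theorem \cite{Gle50}, a free action of a compact Lie group is locally trivial. So there are a finite open cover $(U_i)$ of $W$ and continuous equivariant maps $\xi_i$ from the preimage of $U_i$ to $Z$. Take a partition of unity $(\psi_i)$ with $\operatorname{supp}\psi_i\subseteq U_i$. In the second statement, choose it so that it factors through some $W_{n_0}$.

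If $\bar x'$ is close to $\bar x$, then the elements $\xi_i(x')-\xi_i(x)$ with $\bar x\in\operatorname{supp}\psi_i$ are defined and close to each other. Let $\theta(x,x')$ be their barycenter with weights $\psi_i(\bar x)$. Additivity holds for large $n$ because the weights at $x$, $x'$ and $x''$ then agree.
\end{proof}

By compactness, if $\theta(x,x')=0$ and $(\bar x,\bar x')$ is close to the diagonal, then $(x,x')$ is close to the diagonal. Conversely, $\theta$ is small near the diagonal of $X$.

\subsection{Translations}

Let $\pi$ be distal. For $j\ge0$ the groups $(F_{j+r})_{r\ge0}$ form a filtration. Let $\Phi_j^k\subseteq\Phi^k$ be its $k$-th cube group. For $c\in C^k(M)$ put
$$O_j(c)=c\,\Phi_j^k\,x_0\subseteq X^{[k]}.$$
Note that $O_j(c\varphi)=O_j(c)$ for $\varphi\in\Phi_j^k$.

\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item $C^k(R_\pi)=\{(cx_0,\xi):c\in C^k(M),\ \xi\in O_0(c)\}$.
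\item The set $\{(c,\xi):c\in C^k(M),\ \xi\in O_j(c)\}$ is closed.
\item Let $\xi\in O_j(c)$ and $\sigma=\{\omega_{k+1}=\dots=\omega_{k+j}=1\}\subseteq\{0,1\}^{k+j}$. The configuration equal to $(cx_0,\xi)$ on $\sigma$, and to $(cx_0,cx_0)$ on the other faces parallel to $\sigma$, lies in $C^{k+j}(R_\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Phi} and \eqref{eq:distal}, the set in (2) with $j=0$ is the image of $C^k(\hR)$ under $(c,c')\mapsto(c,c'x_0)$. This proves (1), and (2) for $j=0$.

In general let $\tilde c\in C^{k+j}(M)$ be the cube equal to $c$ on every face parallel to $\sigma$. Given $\xi\in X^{[k]}$, let $\tilde\xi$ equal $\xi$ on $\sigma$ and $\tilde cx_0$ elsewhere. Both (2) and (3) will follow once we show that $\xi\in O_j(c)$ if and only if $\tilde\xi\in O_0(\tilde c)$.

An element of $\Phi_j^k$, placed on $\sigma$ and extended by the identity, lies in $\Phi^{k+j}$. This gives one direction. Conversely, let $\tilde\xi=\tilde c\varphi x_0$ with $\varphi\in\Phi^{k+j}$. Then $\varphi$ has values in $A$ on the complement of $\sigma$, which is downward closed. By Lemma \ref{lem:algebra}(1) we can multiply $\varphi$ on the right by an element of $\Phi^{k+j}\cap A^{[k+j]}$ to make it trivial there. Then only vertices $v\in\sigma$ occur in \eqref{eq:normal}, so $\varphi|_\sigma\in\Phi_j^k$.
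\end{proof}

\begin{definition}
A homeomorphism of $X$ is a {\bf $j$-translation} if it maps $O_j(c)$ onto itself for every $k\ge0$ and every $c\in C^k(M)$.
\end{definition}

The $j$-translations form a group. This group is normalized by $G$, since $gO_j(c)=O_j(gc)$. It preserves the fibers of $\pi$ (take $k=0$), and it contains the $(j+1)$-translations.

\begin{lemma}\label{lem:commute}
If $\pi$ has order $d$ and $i+j\ge d$, then every $i$-translation $l$ commutes with every $j$-translation $l'$.
\end{lemma}

\begin{proof}
Choose faces $\sigma,\tau\subseteq\{0,1\}^{i+j}$ of codimensions $i,j$ which meet in a single vertex $v$. An element of $\Phi^j_i$, placed on $\sigma$ and extended by the identity, lies in $\Phi^{i+j}$. Hence the maps $[l^{\pm1}]_\sigma$ preserve each set $O_0(c)$, and likewise the maps $[l'^{\pm1}]_\tau$. By \eqref{eq:comm}, so does $[[l,l']]_v$. Taking $c$ constant, we get $(x,[l,l']x)\in\RP^{[i+j]}(\pi)=\Delta$ for all $x$.
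\end{proof}

\subsection{Repairing lifts}\label{sub:repair}

In this subsection $\pi$ is principal of order $d\ge2$, and its top structure group $Z=K_{d-1}$ is a Lie group. Put $W=X_{d-1}$, with base point $w_0$ and Ellis group $B=F_{d-1}A$. Let $\chi\colon B\to Z$ be the quotient map, so that $pbx_0=px_0+\chi(b)$. We write $O^W_j(c)=c\,\Phi_j^nw_0$ for $c\in C^n(M)$.

Fix $0\le j\le d-1$ and put $k=d-j\ge1$. Let $P^n\subseteq Z^{[n]}$ be generated by the $[z]_\tau$ with $\operatorname{codim}\tau<k$. By \eqref{eq:normal}, a configuration $t$ lies in $P^n$ if and only if $\partial t=0$ on every $k$-dimensional face. In particular $P^k=\ker\partial$.

\begin{lemma}\label{lem:vertical}
For $c\in C^n(M)$, the fibers of the map $O_j(c)\to O^W_j(c)$ are exactly the $P^n$-orbits in $O_j(c)$, and $O_j(c)+P^n=O_j(c)$.
\end{lemma}

\begin{proof}
For $\varphi,\varphi'\in\Phi_j^n$, we have $c\varphi w_0=c\varphi'w_0$ if and only if $\varphi^{-1}\varphi'\in B^{[n]}$. So it suffices to show that $\chi(\Phi_j^n\cap B^{[n]})=P^n$. By Lemma \ref{lem:algebra}(1), $\Phi_j^n\cap B^{[n]}$ is the cube group of the filtration $(B\cap F_{j+r})_r$. The image of $B\cap F_{j+r}$ is $Z$ for $r<k$, because $\chi(F_{d-1})=Z$. It is zero for $r\ge k$, because $F_d\subseteq A$.
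\end{proof}

In particular every element of $Z$ is a $j$-translation.

\begin{proposition}\label{prop:lift}
For every neighborhood $\mathcal U$ of the identity in $\Homeo(X)$, every sufficiently small $j$-translation $l$ of $W$ lifts to a $j$-translation in $\mathcal U$ which commutes with $Z$.
\end{proposition}

\begin{proof}
Let $\lambda(x)$ be the point over $l(\bar x)$ with $\theta(x,\lambda(x))=0$. Then $\lambda$ is a small homeomorphism which lifts $l$ and commutes with $Z$.

\emph{Step 1: the discrepancy.} Let $c\in C^k(M)$. There is $\varphi\in\Phi_j^k$ with $l(cw_0)=c\varphi w_0$. Thus
$$\lambda(cx_0)=c\varphi x_0+t\qquad\text{for some }t\in Z^{[k]}.$$
By Lemma \ref{lem:vertical}, $D(c):=\partial t$ does not depend on $\varphi$. It is the unique $z\in Z$ such that $\lambda(cx_0)-[z]_\one\in O_j(c)$. By Lemma \ref{lem:leaves}(2), $D$ has a closed graph, so it is continuous.

By Lemma \ref{lem:leaves}(3), there is a $d$-cube of $R_\pi$ with one vertex of the form $(x,\lambda(x)-D(c))$, all of whose other vertices have the form $(x',x')$ or $(x',\lambda(x'))$. By Lemma \ref{lem:stable}, $D$ is uniformly small when $l$ is small.

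\emph{Step 2: $D(\bg\cdot p)$ is a $k$-cocycle on $M$.} Suppose that the concatenations $(c_1,c_2)$, $(c_2,c_3)$ and $(c_1,c_3)$, along a given axis, are $k$-cubes. Choose $(\varphi_1,\varphi_2)$ and $(\varphi_2',\varphi_3)$ in $\Phi_j^k$ for the first two, as in Step 1. Then $b=\varphi_2^{-1}\varphi_2'$ lies in $\Phi_j^{k-1}\cap B^{[k-1]}$. Multiplying the second choice on the right by $(b,b)^{-1}$, we may assume that $\varphi_2'=\varphi_2$. Then
$$(\varphi_1,\varphi_3)=(\varphi_1,\varphi_2)(\varphi_2,\varphi_2)^{-1}(\varphi_2,\varphi_3)\in\Phi_j^k$$
is a valid choice for $(c_1,c_3)$. Write $\lambda(c_rx_0)=c_r\varphi_rx_0+t_r$. The three values of $D$ are $\partial t_2-\partial t_1$, $\partial t_3-\partial t_2$ and $\partial t_3-\partial t_1$. So the third is the sum of the first two. For orbit cubes this is the cocycle identity.

\emph{Step 3: $D(\bg\cdot p)$ depends only on $\bg$ and $pw_0$.} If $p'w_0=pw_0$, then $up'=upb$ for some $b\in B$. Since $u$ commutes with $G$, \eqref{eq:distal} gives
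$$gp'(b^{-1}fb)x_0=gpfbx_0=gpfx_0+\chi(b)\qquad(g\in G,\ f\in F).$$
The constant $b$ normalizes $\Phi_j^k$. So replacing $p$ by $p'$ shifts both $(\bg\cdot p)x_0$ and $O_j(\bg\cdot p)$ by the constant $\chi(b)$. As $\lambda$ commutes with $Z$, the discrepancy is unchanged.

\emph{Step 4: the repair.} We have obtained a small $k$-cocycle on $W$. By Lemma \ref{lem:GH}(1) it equals $\partial^kf$ for a small continuous $f\colon W\to Z$. Replace $\lambda$ by $x\mapsto\lambda(x)-f(\bar x)$. This map lies in $\mathcal U$ if $l$ is small enough. Its discrepancy vanishes on orbit cubes, hence on all of $C^k(M)$.

Now let $c\in C^n(M)$, with $n$ arbitrary. Write $\lambda(cx_0)=\xi+t$ with $\xi\in O_j(c)$. Then $\partial t=0$ on every $k$-dimensional face. So $t\in P^n$ and $\lambda(cx_0)\in O_j(c)$. Applying this to $c\varphi$ for $\varphi\in\Phi_j^n$, we see that $\lambda$ maps $O_j(c)$ into itself. It covers a bijection of $O_j^W(c)$ and commutes with $P^n$. By Lemma \ref{lem:vertical} it maps $O_j(c)$ onto itself.
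\end{proof}

\subsection{Construction of the Lie group}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
We prove by induction on $d$ that Definition \ref{def:nil} holds, with $L_j$ consisting of $j$-translations. For $d=1$ take $L=K_0^\circ$. Its elements are induced by right multiplications by elements of $F$, so they are $0$-translations.

Let $d\ge2$ and keep the notation of \S\ref{sub:repair}. Let $L^W_\bullet$ be the filtered group obtained for $W$, so that $L^W_{d-1}=\{1\}$. Let $\cL$ be the group of $0$-translations of $X$ which commute with $Z$ and cover an element of $L^W$. It is normalized by $G$. The natural homomorphism $\rho\colon\cL\to L^W$ is continuous. It is open by Proposition \ref{prop:lift}, and hence onto.

An element of $\ker\rho$ has the form $x\mapsto x+h(\bar x)$ with $h$ continuous. Lemma \ref{lem:vertical}, with $j=0$, gives $\partial^dh=0$. If $h$ is small, then it is constant by Lemma \ref{lem:GH}(2). So $Z$ is an open subgroup of $\ker\rho$. An extension of a Lie group by a Lie group is a Lie group \cite[Theorem 3.1]{Gle51}. Hence $\cL$ is a Lie group.

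Put $L_j=\rho^{-1}(L_j^W)^\circ$ for $j\le d-1$, and put $L=L_0$ and $L_d=\{1\}$. Then $\rho(L_j)=L_j^W$ and $L_{d-1}=Z^\circ$. A small element of $L_j$ differs from the lift of its image given by Proposition \ref{prop:lift} by a small element of $\ker\rho$, that is, by an element of $Z$. So it is a $j$-translation. Small elements generate $L_j$, so $L_j$ consists of $j$-translations.

The inclusions $[L_i,L_j]\subseteq L_{i+j}$ for $i+j\le d-1$, and (N1) for $j\le d-2$, follow from the same inclusions in $L^W$ by connectedness. For $i+j\ge d$ we use Lemma \ref{lem:commute}. For $j=d-1$, (N1) holds because $Z$ commutes with $G$ and $L$.

We check (N2). A small element fixing $x$ has trivial image in $L^W$. It therefore lies in $Z$, and so it is trivial. Thus $\Lambda_x$ is discrete. For $j\le d-1$ let $L_j'=L_j\cap\rho^{-1}(\Lambda_{\bar x})$. This subgroup is cocompact in $L_j$, by (N2) for $W$ and the openness of $\rho$. The map $l\mapsto lx-x$ is a homomorphism $L_j'\to Z$. Its kernel is $\Lambda_x\cap L_j$, and it is the identity on $Z^\circ$. Hence $Z^\circ(\Lambda_x\cap L_j)$ has finite index in $L_j'$, and $\Lambda_x\cap L_j$ is cocompact in $L_j$.

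Finally we check (N3). Let $(x,x')\in R_\pi$ be close to the diagonal. Then $\bar x'=\rho(l)\bar x$ for a small $l\in L$, by (N3) for $W$ and the openness of $\rho$. So $x'=lx+z$ with $z\in Z$ small, and such a $z$ lies in $Z^\circ\subseteq L$.
\end{proof}

\section{Approximating by Lie-fibered extensions}\label{sec:approx}

In this section $G$ has a dense subgroup generated by a compact set $\Sigma$. All factors of $X$ are understood to lie over $Y$.

\begin{theorem}\label{thm:approx}
Let $X\to Y$ be principal of order $d$, and let $H$ be a compact group acting continuously on $X$ by automorphisms over $Y$. Then the $H$-invariant Lie-fibered factors of $X$ form a directed family with inverse limit $X$.
\end{theorem}

Call a factor of $X$ {\bf fine} if its equivalence relation lies in a prescribed neighborhood of the diagonal. By the next lemma, it suffices to construct arbitrarily fine $H$-invariant Lie-fibered factors.

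\begin{lemma}
A Lie-fibered factor $X'$ of $X$ is a factor of every sufficiently fine factor $X''$ of $X$.
\end{lemma}

\begin{proof}
Let $A'$ and $A''$ be the Ellis groups. The set $A''x_0$ lies in a small neighborhood of $x_0$. Suppose that $A''\subseteq F_jA'$, which is true for $j=0$. The image of $A''$ in the $j$-th structure group of $X'$ is then a small subgroup of a Lie group, so it is trivial. Thus $A''\subseteq F_{j+1}A'$. After $d$ steps we get $A''\subseteq A'$. By \eqref{eq:distal}, the map $M\to X'$ factors through $X''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
We induct on $d$. For $d=1$, the group $K_0$ contains every automorphism over $Y$. By the Peter--Weyl theorem it has arbitrarily small closed normal subgroups with Lie quotient. The quotients of $X$ by these subgroups are the required factors.

Let $d\ge2$, $W=X_{d-1}$ and $Z=K_{d-1}$. As $Z$ is the group of all automorphisms of $X$ over $W$, the group $H$ acts on it continuously by conjugation. Write $h_*$ for this action, and put $g_*={\rm id}$ for $g\in G$. Each character of $Z$ has a finite $H$-orbit. So $Z$ has arbitrarily small closed $H$-invariant subgroups with Lie quotient. The quotient of $X$ by such a subgroup is principal, with the same factor $W$. We may therefore assume that $Z$ is a Lie group. Then $H$ acts on $Z$ through a finite group.

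By induction $W=\varprojlim W_n$, where the $W_n$ are $H$-invariant Lie-fibered factors of order $d-1$. Let $R_n\subseteq W\times W$ be the relation defining $W_n$, and let $R_n^X\subseteq R_\pi$ be its preimage in $X\times X$. The sets $R_n$ decrease to the diagonal. Take $\theta$ as in the second statement of Lemma \ref{lem:theta}. We call a function $\eta$ on $R_n$ or $R_n^X$ \emph{additive} if $\eta(a,a'')=\eta(a,a')+\eta(a',a'')$.

\emph{Step 1: averaging over fibers.} Let $V_j$ be the image of $W$ in $W_n\times X_j$. Then $V_0=W_n$ and $V_{d-1}=W$. Each $V_{j+1}$ is a minimal subset of a $K_j$-extension of $V_j$, so it is a compact group extension of $V_j$. Iterated Haar integration gives a probability measure $\mu_w$ on the $R_n$-class of $w$. It depends only on that class, is continuous in $w$, and satisfies $g\mu_w=\mu_{gw}$. For a continuous additive $\eta\colon R_n\to\bR^m$ put
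$$J\eta(w)=\int\eta(w',w)\,d\mu_w(w').$$
The operator $J$ is linear, commutes with $G$ and does not increase the uniform norm. The function $J\eta$ is continuous, and
\begin{equation}\label{eq:potential}
\eta(w,w')=J\eta(w')-J\eta(w).
\end{equation}

\emph{Step 2: correcting $\theta$.} For $(x,x')\in R_n^X$ and $\bg\in G^d$, put
$$D(\bg;\bar x,\bar x')=\partial^d\theta(\bg;(x,x')).$$
This depends only on $\bg$, $\bar x$ and $\bar x'$. It is a $d$-cocycle on $R_n$, and it is additive for each $\bg$.

We claim that $D$ is uniformly small when $n$ is large. By Lemmas \ref{lem:leaves}(1) and \ref{lem:vertical}, the configuration $(\bg\cdot x,\ \bg\cdot x'+t)$ is a cube of $R_\pi$ whenever $\partial t=0$. Choose $t$ so that $\theta$ vanishes at every vertex but $\one$. The value of $\theta$ at $\one$ is then $D(\bg;\bar x,\bar x')$. The other vertices are close to the diagonal, since they lie in $R_n^X$ and $\theta$ vanishes on them. The claim follows from Lemma \ref{lem:stable}.

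Lift $D$ to $\bR^m$. Then $JD$ is a small $d$-cocycle on $W$. By Lemma \ref{lem:GH}(1) it equals $\partial^df$ with $f$ small. Put
$$\theta'(x,x')=\theta(x,x')-\exp\big(f(\bar x')-f(\bar x)\big)\qquad\text{on }R_n^X.$$
This function is continuous, additive and close to $\theta$, and it transforms under $Z\times Z$ as $\theta$ does. By \eqref{eq:potential}, $\partial^d\theta'=0$.

\emph{Step 3: invariance.} For $h\in\Sigma\cup H$ put
$$\eta_h(\bar x,\bar x')=\theta'(hx,hx')-h_*\theta'(x,x').$$
This is a well defined continuous additive function on $R_n$. Since $h$ commutes with $G$, we have $\partial^d\eta_h=0$.

The same expression formed with $\theta$ is jointly continuous in $(h,\bar x,\bar x')$ and vanishes when $\bar x=\bar x'$. As $\Sigma$ and $H$ are compact and $f$ is small, $\eta_h$ is small for large $n$, uniformly in $h$. Lift it to $\bR^m$. Then $\partial^dJ\eta_h=0$, so $J\eta_h$ is constant by Lemma \ref{lem:GH}(2). By \eqref{eq:potential}, $\eta_h=0$.

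\emph{Step 4: the factor.} Let $S=\{(x,x')\in R_n^X:\theta'(x,x')=0\}$. This is a closed equivalence relation, invariant under $Z$. By Step 3 it is invariant under $H$ and under a dense subgroup of $G$, hence under $G$. The factor $X/S$ is as fine as we wish when $n$ is large.

The group $Z$ acts freely on $X/S$ with quotient $W_n$. By Theorem \ref{thm:equivalence}(2), $X/S$ has order $d$ over $Y$, and its $\RP^{[d-1]}$-classes are the $Z$-orbits. So $(X/S)_{d-1}=W_n$, and $X/S$ is Lie-fibered with top structure group $Z$.
\end{proof}

\section{Nil-extensions have finite order}\label{sec:converse}

In this section we prove the converse of Theorem \ref{thm:lie} and complete the proof of Theorem \ref{thm:structure}.

\begin{proposition}\label{prop:converse}
A homogeneous $d$-step nil-extension has order $d$.
\end{proposition}

\begin{proof}
Fix $k\ge0$, and put $\Psi=\HK^k(L_\bullet)$ and $\Psi_j=\Psi\cap L_j^{[k]}$. By (N1) and \eqref{eq:comm}, $\HK^k(G)$ normalizes each $\Psi_j$ and acts trivially on $\Psi_j/\Psi_{j+1}$. We first show that the $\HK^k(G)$-invariant set
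$$E_j^k=\{(\xi,\varphi\xi):\xi\in C^k(X),\ \varphi\in\Psi_j\}$$
is closed.

Fix $x\in X$. By Lemma \ref{lem:algebra}(1), each element of $\Psi_j$ is, modulo $\Psi_{j+1}$, a product of factors $[l_v]_{\sigma_v}$ with $|v|\le j$ and $l_v\in L_j$. For $j=0$ there is a single factor. For $j\ge1$ the group $\Psi_j/\Psi_{j+1}$ is abelian. So (N2) gives a compact set $C_j\subseteq\Psi_j$ with
$$\Psi_j=C_j\,\Psi_{j+1}\,(\Psi_j\cap\Lambda_x^{[k]}).$$
This equality remains true if the last factor is conjugated by $\gamma\in\HK^k(G)$, because $\gamma$ acts trivially modulo $\Psi_{j+1}$. The conjugated factor fixes the cube $\gamma x$. Hence $\Psi_j\gamma x=C_j\Psi_{j+1}\gamma x$. Iterating, we get
$$\Psi_j\xi=C_jC_{j+1}\cdots C_{d-1}\xi$$
for every $\xi$ of the form $\gamma x$. Such cubes are dense in $C^k(X)$, so by compactness the equality holds for all $\xi\in C^k(X)$. Thus $E_j^k$ is closed. In particular, taking $k=0$, each $X/L_j$ is a factor of $X$.

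Next we show that $\pi$ is distal. By (N3), a proximal pair in $R_\pi$ has the form $(x,lx)$ with $l\in L$. If $l\in L_j$, then by (N1) $l$ induces an automorphism of the minimal system $X/L_{j+1}$. An automorphism which moves some point to a proximal point is the identity. So $lx\in L_{j+1}x$. After $d$ steps we get $lx=x$.

Finally, suppose that a $d$-cube of $R_\pi$ has $(y,y')$ at $\one$ and is diagonal elsewhere. It is a limit of orbit cubes of pairs $(x_i,x_i')$ which approach the diagonal. By (N3), eventually $x_i'\in Lx_i$, and so the cube lies in $E_0^d$. By Lemma \ref{lem:universal}(3), its orbit closure contains a cube $(x,\varphi x)$ with constant first component and $\varphi\in\HK^d(L_\bullet)$. This cube is still diagonal away from $\one$, so $\varphi_\omega\in\Lambda_x$ for $\omega\ne\one$. Lemma \ref{lem:algebra}(1) gives $\varphi_\one\in\Lambda_xL_d=\Lambda_x$. Hence $(y,y')$ is proximal, and $y=y'$.
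\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Suppose that $\pi$ has order $d$. Write $X=\tX/H$ as in Proposition \ref{prop:principal}. By Theorem \ref{thm:approx}, $\tX=\varprojlim\tX_n$, where the $\tX_n$ are $H$-invariant Lie-fibered factors. By Theorem \ref{thm:lie}, each $\tX_n$ is a homogeneous $d$-step nil-extension of $Y$. Since $H$ is compact, $X=\varprojlim\tX_n/H$.

Conversely, a $d$-step nil-extension has order $d$ by Proposition \ref{prop:converse} and Theorem \ref{thm:equivalence}(2). Factor maps over $Y$ send $\RP^{[d]}$ into $\RP^{[d]}$. So an inverse limit of extensions of order $d$ has order $d$.
\end{proof}

\begin{remark}\label{rem:levi}
Let $\pi$ be a homogeneous $d$-step nil-extension. The group $L/L_1$ acts on the minimal system $X/L_1$ by automorphisms. So the stabilizer of a point, which is discrete and cocompact, acts trivially and is normal. Thus $L/L_1$ covers a compact Lie group.

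Let $N$ be the identity component of the preimage in $L$ of the center of $L/L_1$, and let $S$ be a Levi subgroup of $L$. Then $S$ is compact semisimple and $L=SN$. Both $G$ and $L$ act trivially on the successive quotients of $N\supseteq L_1\supseteq\cdots\supseteq L_d$. Hence $G$ and $N$ generate a $d$-step nilpotent group, and the compact group $S$ centralizes $N$. It follows that $S$ is the only Levi subgroup, so $G$ normalizes it. The group $[G,S]$ is connected and lies in the finite group $S\cap L_1$, so it is trivial.
\end{remark}

\begin{remark}\label{rem:HKM}
If $Y$ is a point, then $F=\Gamma$ and $C^k(\hR)=C^{k+1}(M)$. So $F_j=\Gamma_{j+1}$, and $[F,F_j]\subseteq F_{j+1}$ for all $j$. Every system of order $d$ is therefore principal, with $K_0$ abelian, and no group $H$ is needed. For $G=\bZ$ and a Lie-fibered system, $L\rtimes\bZ$ is a $d$-step nilpotent Lie group which acts transitively with discrete stabilizers. So Theorems \ref{thm:lie} and \ref{thm:approx} give the structure theorem of \cite{HKM10}.
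\end{remark}

\section{Distal extensions are fibrations}\label{sec:fibration}

In this section $G$ is an arbitrary group, and $\Gamma_\bullet$ is the filtration of Lemma \ref{lem:universal}. We use the following facts from \cite[Theorems 3.8 and 6.1, Lemma A.5]{GGY18}. For a minimal system $X$, the relation $\NRP^{[s]}(X)$ is a closed invariant equivalence relation which contains the proximal pairs. A factor map $X\to X'$ sends it onto $\NRP^{[s]}(X')$.

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
(1) Let $\lambda$ be a $k$-corner of $X$. Write the given cube of $Y$ as $cy_0$ with $c\in C^k(M)$. We modify $c$ one vertex at a time, without changing $cy_0$, until $cx_0$ extends $\lambda$.

Let $v\ne\one$, and suppose that $c_\omega x_0=\lambda_\omega$ for all vertices $\omega$ preceding $v$. By distality, $\lambda_v=c_vfx_0$ for some $f\in F$. The restriction of $\lambda$ to the face $\tau=\{\omega\le v\}$ is a cube, say $c'x_0$ with $c'\in C^{|v|}(M)$. The element
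$$\varphi=(uc|_\tau)^{-1}uc'\in\Gamma^{|v|}$$
has values in $A$ away from $v$, and $\varphi_v\in fA$. By Lemma \ref{lem:algebra}(1), $f\in\Gamma_{|v|}A$. So we may choose $f\in\Gamma_{|v|}\cap F$. Now $c[f]_{\sigma_v}$ is a cube of $M$ with the same image in $Y$ as $c$. It agrees with $c$ at the vertices preceding $v$, and it gives the value $\lambda_v$ at $v$. This completes the inductive step.

(2) Let $\pi$ be an $s$-fibration and let $(x,x')\in\NRP^{[s]}(\pi)$. The constant cube $x$ and the cube with $x'$ at $\one$ and $x$ elsewhere have the same corner and the same image. So $x=x'$.

Conversely, let $\NRP^{[s]}(\pi)=\Delta$. Then $\pi$ is distal, and it is a fibration by (1). For $f\in\Gamma_{s+1}\cap F$, the cube $[f]_\one x_0$ shows that $(x_0,fx_0)\in\NRP^{[s]}(\pi)$. Thus $\Gamma_{s+1}\cap F\subseteq A$. Now let $cx_0$ and $c'x_0$ be $(s+1)$-cubes with the same corner and the same image in $Y$. The element $\varphi=(uc)^{-1}uc'$ has values in $A$ away from $\one$, and $\varphi_\one\in F$. By Lemma \ref{lem:algebra}(1), $\varphi_\one\in(\Gamma_{s+1}\cap F)A=A$. By \eqref{eq:distal}, the two cubes coincide.

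(3) The system $X'=X/\NRP^{[s]}(\pi)$ embeds in $Y\times X/\NRP^{[s]}(X)$, and $\NRP^{[s]}$ is trivial on the second factor. So a pair in $\NRP^{[s]}(X')$ which lies over a single point of $Y$ is diagonal. Apply (2) to $X'\to Y$.
\end{proof}

\end{document}
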